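# Serre's quantum problem and Stafford's two-generator problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated projective module of rank at least two over a quantum torus or a quantum affine space is free, for every field and all parameters. The main tool is a cyclicity theorem for noetherian modules. It also shows that every right ideal of a simple right noetherian ring with finite Krull dimension and infinite centre is generated by two elements.

## 1. Introduction

Let $k$ be a field and $q=(q_{ij})$ an $n\times n$ matrix over $k$ with $q_{ii}=1$ and $q_{ji}=q_{ij}^{-1}$. For $0\le r\le n$, the *quantum polynomial ring* is

$$A=k_q[x_1^{\pm1},\dots,x_r^{\pm1},x_{r+1},\dots,x_n],\qquad x_jx_i=q_{ij}x_ix_j .$$

For $r=n$ this is the *quantum torus* $T$.

Yoshii [Y] classified quantum tori with graded involution because they coordinatize extended affine Lie algebras. Such Lie algebras are built from matrices over $T$, and the isomorphism and conjugacy problems for them lead to direct summands of free $T$-modules; see [CNP]. The question of which projective $A$-modules are free is known as *Serre's quantum problem* [A3].

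### Previous results

For commutative $A$, all finitely generated projective modules are free (Quillen, Suslin, Swan; see [L]). In the noncommutative setting there are non-free projective modules of rank one [S3, A3], so the question concerns rank at least two.

Artamonov answered it for parameters in general position [A1], and treated roots of unity in [A2]. For tori at roots of unity in characteristic zero, it is also a case of Stavrova's theorem on isotropic groups [St]. These hypotheses exclude even the standard one-parameter case, where $q_{ij}=q$ for $i<j$, $q$ is not a root of unity and $n\ge3$. For arbitrary parameters, the best general result I know is freeness in rank greater than the Krull dimension of $A$ [MR, Ch. 11].

A related conjecture says that every right ideal of a simple noetherian ring is generated by two elements; see [CL], and [Be] for the history of these questions. Stafford proved the bound $\operatorname{Kdim}R+1$ in general [S1] and the bound two for Weyl algebras [S2]. He conjectured that finitely generated torsion modules over Weyl algebras are cyclic. Albert, Moser and Philipp [AMP] recently proved this using characteristic varieties and Gabber's theorem. They also report extensions to differential operators on smooth affine varieties and to simple filtered algebras.

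### New results

**Theorem A.** For all $k,q,r,n$, every finitely generated projective $A$-module of rank at least two is free.

In particular, a ring Morita equivalent to $A$ is either a domain or a matrix ring over $A$. Also, every decomposition of $A^m$ into summands of rank at least two is conjugate under $GL_m(A)$ to a coordinate decomposition.

**Theorem B.** If some $q_{ij}$ is not a root of unity, then $T$ has stable rank at most two. Moreover, for $m\ge3$ the group $GL_m(T)$ is generated by elementary and diagonal matrices.

The bound is independent of $n$ and of the dimension of the centre. It is an algebraic counterpart of Rieffel's results on non-rational noncommutative tori [R].

**Theorem C.** Let $R$ be a simple right noetherian ring of finite right Krull dimension whose centre is infinite, as is automatic in characteristic zero. Then:

1. Every finitely generated torsion right module is cyclic. For all regular $c,c'\in R$ there is $w\in R$ with $cR+wc'R=R$.
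2. Every right ideal is generated by two elements.
3. $R$ has stable rank at most two.

No filtration is assumed. The theorem covers Weyl algebras, simple quantum tori, and simple factor rings of enveloping algebras of finite-dimensional Lie algebras and of polycyclic group algebras over infinite fields. We do not settle the two-generator conjecture for finite centre or infinite Krull dimension.

**Theorem D.** Let $\mathfrak g$ be a finite-dimensional solvable Lie algebra over an algebraically closed field of characteristic zero. Every finitely generated projective $U(\mathfrak g)$-module of rank at least two is free.

### Conventions and quoted facts

Modules are right modules. $\operatorname{Kdim}$ is Gabriel–Rentschler Krull dimension, with $\operatorname{Kdim}0=-1$. A module is *torsion* if each element is killed by a regular element.

A row $v=(a_1,\dots,a_m)$ over a ring $R$ is *unimodular* if $\sum a_iR=R$. It is *completable* if $vg=e_1=(1,0,\dots,0)$ for some $g\in GL_m(R)$. For unimodular $v$, this means that the kernel of $v:R^m\to R$ is isomorphic to $R^{m-1}$. If all unimodular rows of length at least three are completable, then cancelling one free summand at a time shows that stably free modules of rank at least two are free.

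The stable rank satisfies $\operatorname{sr}R\le s$ if for every unimodular $(a_1,\dots,a_{s+1})$ some row $(a_i+a_{s+1}t_i)_{i\le s}$ is unimodular.

We use Goldie's theorem and the following standard facts.

**(F1)** If $R\neq0$ is right noetherian and $c$ is regular, then $\operatorname{Kdim}R/cR<\operatorname{Kdim}R$ [MR, Ch. 6].

**(F2)** $A$ is a noetherian domain with $\operatorname{Kdim}A\le n$. Its finitely generated projective modules are stably free, and $A^\times\to K_1(A)$ is onto. The last two assertions follow, one variable at a time, from homotopy invariance and localization for skew polynomial extensions of regular noetherian rings [Q, §§5–6], [MR, Ch. 12].

**(F3)** If $m>\operatorname{sr}R$, then the elementary group $E_m(R)$ is transitive on unimodular rows of length $m$, and it is the kernel of $GL_m(R)\to K_1(R)$. Artinian rings have stable rank one. A module-finite algebra over a one-dimensional commutative noetherian ring has stable rank at most two [Ba, V].

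## 2. A cyclicity theorem

In this section $k$ is an infinite field and $R$ is a $k$-algebra. We first extend a familiar fact about pencils of matrices. Write $\ell$ for length.

**Lemma 2.1.** Let $f,g:X\to Y$ be morphisms between objects of finite length in a $k$-linear abelian category. For all but finitely many $\lambda\in k$,

$$\ell\big(\operatorname{coker}(f+\lambda g)\big)\le \ell\big(Y/(f(X)+g(\ker f))\big)\le\ell(\operatorname{coker}f).$$

*Proof.* First suppose $f$ is a monomorphism. We claim that the kernels of $f+\lambda_i g$, for distinct nonzero $\lambda_i$, have direct sum.

Let $\xi_i$ be morphisms from a common object to $X$ with $(f+\lambda_ig)\xi_i=0$ and $\sum\xi_i=0$. Applying $g$ and cancelling $f$ gives $\sum\lambda_i^{-1}\xi_i=0$. By iteration, $\sum\lambda_i^{-j}\xi_i=0$ for all $j\ge0$. Vandermonde's determinant now gives $\xi_i=0$, proving the claim.

Thus $f+\lambda g$ is a monomorphism for almost all $\lambda$. Dually, if $g$ is an epimorphism, then so is $f+\lambda g=\lambda(g+\lambda^{-1}f)$ for almost all $\lambda$.

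In general, let $W$ be the largest subobject of $X$ with $f(W)\subseteq g(W)$. The subobject $f^{-1}(g(W))$ contains $W$ and has the same property, so it equals $W$. Hence $\ker f\subseteq W$, and $f$ induces a monomorphism $X/W\to Y/g(W)$.

For almost all $\lambda$, therefore, $f+\lambda g$ induces a monomorphism $X/W\to Y/g(W)$ and an epimorphism $W\to g(W)$. For such $\lambda$,

$$\ell(\ker(f+\lambda g))=\ell(W)-\ell(g(W))\le\ell(W)-\ell(f(W))=\ell(\ker f).$$

Equivalently, $\ell(\operatorname{coker}(f+\lambda g))\le\ell(\operatorname{coker}f)$.

Finally, for $\lambda\ne0$ the image of $f+\lambda g$ contains $g(\ker f)$. Apply the last inequality with $Y/g(\ker f)$ in place of $Y$. ∎

Call an $R$-module $M$ **thin** if no nonzero factor ring of $R$, viewed as a right module, is a subquotient of a finite direct sum $M^s$. If $M$ is thin, so is every subquotient of $M^s$.

**Theorem 2.2.** Let $M$ be a noetherian $R$-module of finite Krull dimension, and let $J$ be a right ideal such that $M\oplus R/J$ is thin. Then $M=uJ$ for some $u\in M$.

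The device of isolating one element by means of the annihilator of another is used by Stafford [S1, S2]. The new point is an induction on dimension that treats all $J$ at once, so that no generator is spent at any step.

*Proof.* Call a right ideal $J$ *admissible* if $M\oplus R/J$ is thin. An admissible $J$ has two properties:

- $RJ=R$, since the ring $R/RJ$ is a quotient of the module $R/J$.
- $J\cap\operatorname{ann}(u)$ is admissible for each $u\in M$, since $R/(J\cap\operatorname{ann}u)$ embeds in $R/J\oplus M$.

For $d\ge0$, consider the category of noetherian modules of Krull dimension $\le d$, modulo the Serre subcategory of those of dimension $<d$. It is a $k$-linear abelian category in which every object has finite length. Denote this length by $\ell_d$. It is additive, and it vanishes exactly on modules of dimension $<d$.

We prove the following statement by descending induction on $d\ge0$.

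> $(H_d)$ Let $J$ be admissible, and let $L\subseteq M$ be a submodule with $\operatorname{Kdim}M/L<d$. Then every coset of $L$ in $M$ contains an element $u$ with $\operatorname{Kdim}M/uJ<d$.

This is trivial for $d>\operatorname{Kdim}M$, and $(H_0)$ with $L=M$ is the theorem.

Assume $(H_{d+1})$. Fix $J$, $L$ and a coset as in $(H_d)$. By $(H_{d+1})$, the coset contains elements $u$ with $\operatorname{Kdim}M/uJ\le d$. Choose one for which $\ell_d(M/uJ)$ is minimal, and suppose that this length is positive.

Let $N/uJ$ be the largest submodule of $M/uJ$ of dimension $<d$. Then $\operatorname{Kdim}M/N=d$, so $L\not\subseteq N$.

Put $J'=J\cap\operatorname{ann}(u)$. Since $J'$ is admissible, $LJ'=LRJ'=L$. Hence there is $w_0\in L$ with $w_0J'\not\subseteq N$.

We have $\operatorname{Kdim}M/(L\cap N)\le d$. So $(H_{d+1})$, applied to $J'$, gives $w\in w_0+(L\cap N)$ such that

$$Y=M/wJ'\quad\text{satisfies}\quad\operatorname{Kdim}Y\le d.$$

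Still $w\in L$ and $wJ'\not\subseteq N$. By the definition of $N$, the module $(uJ+wJ')/uJ$ has dimension $d$. Therefore

$$\ell_d\big(M/(uJ+wJ')\big)<\ell_d(M/uJ).\tag{1}$$

Define $f,g:J\to Y$ by $f(a)=ua+wJ'$ and $g(a)=wa+wJ'$. Both maps factor through $X=J/(\ker f\cap\ker g)$. This module embeds in $Y^2$, so it is noetherian of dimension $\le d$.

For $\lambda\in k^\times$ we have $(u+\lambda w)J\supseteq(u+\lambda w)J'=wJ'$. Consequently

$$\operatorname{coker}(f+\lambda g)=M/(u+\lambda w)J,\qquad \operatorname{coker}f=M/(uJ+wJ').$$

Both are quotients of $Y$. By Lemma 2.1 in the quotient category, together with (1), some $\lambda\neq0$ satisfies

$$\ell_d\big(M/(u+\lambda w)J\big)<\ell_d(M/uJ).$$

Since $u+\lambda w$ lies in the given coset, this contradicts minimality. So $\ell_d(M/uJ)=0$, which proves $(H_d)$. ∎

**Corollary 2.3.** Let $R$ be right noetherian of finite Krull dimension. Let $(a,b_2,\dots,b_m)$ be unimodular, with $m\ge3$, and suppose $R/aR$ is thin. Then $aR+bR=R$ for some $b\in b_2+\sum_{i\ge3}b_iR$. Consequently the row is in the $E_m(R)$-orbit of $e_1$.

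*Proof.* In $M=R/aR$, let $u$ be the image of $b_2$ and $L$ the image of $\sum_{i\ge3}b_iR$. Put $J=\operatorname{ann}(u)$. The module $L\oplus R/J$ embeds in $M^2$, so it is thin. By Theorem 2.2, $L=wJ$ for some $w\in L$.

Now $(u+w)R$ contains $(u+w)J=L$. It therefore contains $u$, and equals $M$. Lifting $u+w$ gives $b$.

A row $(a,b,b_3,\dots,b_m)$ with $aR+bR=R$ is carried by elementary operations to a row with third entry $1$, and then to $e_1$. ∎

**Lemma 2.4.** Let $R$ be prime and right noetherian, with simple artinian quotient ring $Q$. Let $H\subseteq R$ be a $k$-subspace such that $HK=Q$ for every nonzero right ideal $K$ of $Q$. If $(a,b_2,\dots,b_m)$ is unimodular, then $a+\sum b_iH$ contains a regular element. The hypothesis on $H$ holds for $H=R$.

*Proof.* Choose $a'\in a+\sum b_iH$ with $a'Q$ of maximal length, and put $K=\{x\in Q:a'x=0\}$. Apply Lemma 2.1 to left multiplication by $a'$ and by $b_ih$, for $h\in H$, on the right $Q$-module $Q$. Maximality gives $b_ihK\subseteq a'Q$.

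If $K\ne0$, it follows that $b_iQ\subseteq a'Q$ for all $i$. Unimodularity then gives $a'Q=Q$, which forces $K=0$. Thus $K=0$ in any case, and $a'$ is a unit of $Q$.

For the last assertion, $RK\cap R$ is a nonzero ideal of $R$, so it contains a regular element. ∎

### Proof of Theorem C

Take $k$ to be the centre of $R$, which is a field. By (F1), a finitely generated torsion module has smaller Krull dimension than $R$. It is therefore thin, because $R$ is its own only nonzero factor ring.

(1) Apply Theorem 2.2 with $J=R$. For the second assertion take $M=R/cR$ and $J=c'R$.

(2) A right ideal $I$ is a direct summand of an essential right ideal $I'$, which contains a regular element $c$. The module $I'/cR$ is torsion, hence cyclic. So $I'$ has two generators, and so does its quotient $I$.

(3) Let $(a,b,c)$ be unimodular. By Lemma 2.4, some $a'=a+bh+ch'$ is regular. By Corollary 2.3, $(a',b')$ is unimodular for some $b'=b+ct$. Then so is

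$$(a'-b'h,\ b')=\big(a+c(h'-th),\ b+ct\big).\tag{2}$$

This proves $\operatorname{sr}R\le 2$. ∎

## 3. Parameters that are not all roots of unity

Throughout this section some $q_{ij}$ is not a root of unity. In particular, $k$ is infinite. Regard $A$ as a subring of $T$, and put $\omega=x_{r+1}\cdots x_n$, with $\omega=1$ if $r=n$. Then $\omega A=A\omega$ and $T=A[\omega^{-1}]$.

Let $\Gamma=\{\gamma\in\mathbb Z^n:x^\gamma\text{ is central}\}$. The centre $Z$ of $T$ is spanned by these monomials and is noetherian. We have $T=\bigoplus_{\mu\in\mathbb Z^n/\Gamma}Zx^\mu$, and conjugation by monomials acts on the summands through distinct characters.

Hence every ideal $I$ of $T$ equals $(I\cap Z)T$. It follows that $\mathfrak pT$ is prime for every $\mathfrak p\in\operatorname{Spec}Z$, and that every proper ideal of $T$ lies in $\mathfrak mT$ for some maximal ideal $\mathfrak m$ of $Z$.

**Lemma 3.1.** If $a\in T$ is regular modulo $\mathfrak mT$ for every maximal ideal $\mathfrak m$ of $Z$, then $T/aT$ is thin.

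*Proof.* Otherwise there are $\mathfrak m$, $s$ and a submodule $L$ of $M=(T/aT)^s$ that maps onto $T/\mathfrak mT$.

The Rees ring $\bigoplus_j\mathfrak m^jT$ is a quotient of a polynomial ring over $T$, so it is noetherian. The usual Artin–Rees argument therefore gives $L\cap M\mathfrak m^j\subseteq L\mathfrak m$ for some $j$. Thus $T/\mathfrak mT$ is a subquotient of $M/M\mathfrak m^j$.

Each $M\mathfrak m^i/M\mathfrak m^{i+1}$ is a quotient of a finite sum of copies of $T/(aT+\mathfrak mT)$. By (F1), $\operatorname{Kdim}M/M\mathfrak m^j<\operatorname{Kdim}T/\mathfrak mT$, a contradiction. ∎

We now construct such elements $a$. By our assumption on $q$, the group $\Gamma$ has infinite index. Put $\Gamma'=\mathbb Q\Gamma\cap\mathbb Z^n$ and write $\mathbb Z^n=\Gamma'\oplus\Lambda_0$, where $\Lambda_0\ne0$.

Choose a homomorphism $\nu:\mathbb Z^n\to\mathbb R$ with kernel $\Gamma'$. It grades $T$, with $Z$ in degree zero. Choose $\eta\notin\Gamma'$ with all coordinates positive. After changing the sign of $\nu$ if necessary, $y=x^\eta$ has positive degree.

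Let $T_{>0}$ be the span of the monomials of positive degree. Let $A^+$ be the span of the monomials of $A$ of nonnegative degree. Then $A^+$ is a subalgebra, and

$$y\in A^+\cap\omega A,\qquad T=\bigcup_{j\ge0}y^{-j}A^+ .$$

**Lemma 3.2.** Let $\mathfrak p\in\operatorname{Spec}Z$. An element $a\in T$ is regular modulo $\mathfrak pT$ if and only if there are $z\in Z\setminus\mathfrak p$ and $f\in T$ with

$$af\in z+T_{>0}+\mathfrak pT.\tag{3}$$

*Proof.* The ring $\bar T=T/\mathfrak pT$ is graded by $\nu$ and is free over the domain $Z/\mathfrak p$. If (3) holds, comparing lowest terms shows that $af$ is regular in $\bar T$. So $af$, and hence $a$, is a unit of the artinian quotient ring of $\bar T$.

Conversely, $D=\bigoplus_{\mu\in\Lambda_0}(Z/\mathfrak p)x^\mu$ is a noetherian domain, and $\bar T$ is a free right $D$-module of finite rank $[\Gamma':\Gamma]$. If $a$ is regular in $\bar T$, then $\bar T/a\bar T$ has rank zero over $D$. So $a\bar T$ contains a nonzero element of $D$.

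Since $\nu$ is injective on $\Lambda_0$, the lowest term of this element has the form $zx^\mu$ with $0\ne z\in Z/\mathfrak p$. Multiplying on the right by $(x^\mu)^{-1}$ gives (3). ∎

Call a triple $(\mathfrak p,z,f)$ as in (3) a *certificate* for $a$. By the lemma, it shows that $a$ is regular modulo $\mathfrak p'T$ for every prime $\mathfrak p'\supseteq\mathfrak p$ with $z\notin\mathfrak p'$. We say that it *covers* these primes.

**Proposition 3.3.** Let $(a,b_2,\dots,b_m)$ be unimodular over $T$. There is $a'\in a+\sum b_i\,yA^+$ such that $T/a'T$ is thin.

*Proof.* First we check that, for every $\mathfrak p$ and every $N\ge1$, the image of $y^NA^+$ in $T/\mathfrak pT$ satisfies the hypothesis of Lemma 2.4.

Let $K$ be a nonzero right ideal of the quotient ring $Q$ of $T/\mathfrak pT$. Then $yA^+K\subseteq A^+K$, and these two right ideals have the same length because $y$ is a unit. So $y^jA^+K=A^+K$ for all $j\in\mathbb Z$. Taking the union over $j$ gives $y^NA^+K=TK=Q$.

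Now we modify $a$ repeatedly. At each stage we have a closed set $V\subseteq\operatorname{Spec}Z$ and finitely many certificates $(\mathfrak p_j,z_j,f_j)$ for the current $a$, which cover all primes outside $V$. Initially $V=\operatorname{Spec}Z$ and there are no certificates.

If $V\ne\varnothing$, let $\mathfrak p$ be the generic point of an irreducible component of $V$. Choose $N\geq1$ so large that

$$b_i\,y^NA^+f_j\subseteq T_{>0}\quad\text{for all }i,j.$$

By Lemma 2.4, adding a suitable element of $\sum b_iy^NA^+$ makes $a$ regular modulo $\mathfrak pT$. The row stays unimodular, and the old certificates stay valid by the choice of $N$.

Lemma 3.2 supplies a new certificate $(\mathfrak p,z,f)$. We may therefore replace the component $V(\mathfrak p)$ of $V$ by $V(\mathfrak p+Zz)$. This strictly decreases $V$.

Since $\operatorname{Spec}Z$ is noetherian, we reach $V=\varnothing$ after finitely many steps. Lemma 3.1 then applies. ∎

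### Proof of Theorem B

Given a unimodular row $(a,b,c)$ over $T$, apply Proposition 3.3, then Corollary 2.3, then formula (2). This gives $\operatorname{sr}T\le2$.

If $g\in GL_m(T)$ with $m\ge3$, then by (F2) some diagonal matrix has the same class in $K_1(T)$. By (F3), the two matrices differ by an element of $E_m(T)$. ∎

For Theorem A we need a version over $A$.

**Proposition 3.4.** Let $(a,b_2,\dots,b_m)$ be unimodular over $A$, with $m\ge3$ and $a\in1+\omega A$. Then it is in the $E_m(A)$-orbit of $e_1$.

*Proof.* Since $yA^+\subseteq\omega A$, Proposition 3.3 lets us assume that $T/aT$ is thin, while keeping $a\in1+\omega A$. By Corollary 2.3 there are $t_i\in T$ with

$$aT+\Big(b_2+\sum_{i\ge3}b_it_i\Big)T=T.\tag{4}$$

Let $I$ be any right ideal of $A$ containing $a$. Since $I+A\omega=A$, right multiplication by $\omega$ is surjective on $A/I$. The kernels of its powers form an ascending chain of submodules, which stabilizes. So it is also injective. Thus, for $b\in A$,

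$$b\omega^j\in I\ \Longrightarrow\ b\in I.\tag{5}$$

Taking $I=aA+b\omega^jA$ in (5) gives $bA\subseteq aA+bA\omega^j$. Multiplying on the right by $\omega^{-j}$, for all $j$, gives $bT\subseteq aT+bA$. Hence the $t_i$ in (4) can be chosen in $A$.

With this choice, the right ideal $aA+(b_2+\sum b_it_i)A$ contains a power of $\omega$. By (5) it equals $A$. Conclude as in Corollary 2.3. ∎

## 4. Proof of Theorem A

By (F2), it suffices to show that every unimodular row $v$ of length $m\ge3$ over $A$ is completable. We use induction on $n$ and, for fixed $n$, on $n-r$. The case $n=0$ is trivial.

### 4.1. Some parameter is not a root of unity

For $i>r$, let $\pi_i$ be the algebra endomorphism of $A$ that kills $x_i$ and fixes the other variables. The $\pi_i$ are commuting idempotent maps, and $\pi_i(A)$ is a quantum polynomial ring in $n-1$ variables. We arrange successively that $\pi_i(v)=e_1$ for all $i>r$.

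Suppose $\pi_j(v)=e_1$ for $r<j<i$. By induction on $n$, we have $\pi_i(v)=e_1g$ for some $g\in GL_m(\pi_i(A))$. For $r<j<i$,

$$e_1\pi_j(g)=\pi_i\pi_j(v)=e_1 .$$

Replace $g$ by $\pi_j(g)^{-1}g$, for each such $j$ in turn. Each replacement preserves $e_1g$, achieves $\pi_j(g)=1$, and preserves this equation for earlier indices. The row $vg^{-1}$ then has image $e_1$ under $\pi_j$ for all $r<j\le i$.

In the end $v\equiv e_1$ modulo $\bigcap_{i>r}\ker\pi_i=\omega A$, and Proposition 3.4 applies. If $r=n$, that proposition applies directly.

### 4.2. All parameters are roots of unity

We claim no novelty for this case (compare [A2, St]). We include a proof because the induction needs it for all fields and all $r$. The method is that of Horrocks, Quillen and Suslin.

Suppose $q_{ij}^e=1$ for all $i,j$. Let $B$ be the subring of $A$ on the first $n-1$ variables, including those of their inverses that lie in $A$. Put $t=x_n$ and $S=B[t;\sigma]$, where $\sigma$ is conjugation by $t$.

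The $e$-th powers of the generators of $B$ generate a noetherian $k$-algebra $C$. It is central in $S$, and $B$ is a finite $C$-module. The element $z=t^e$ is also central.

**Lemma 4.1.** Let $v$ be a unimodular row over $S$ of length $m\ge3$, and let $f\in C[z]$ be monic. Suppose $vg=e_1$ for some $g\in GL_m(S[f^{-1}])$ whose class in $K_1(S[f^{-1}])$ is trivial. Then $v$ is completable over $S$.

*Proof.* *Local step.* Localize $C$, $B$ and $S$ at a maximal ideal $\mathfrak m$ of $C$, keeping the notation. Put

$$O=B[[t^{-1}]]\subset\hat S=B((t^{-1})),$$

with multiplication twisted by $\sigma$. Since $f$ is a unit of $\hat S$, we may regard $g$ as a matrix over $\hat S$.

The ring $S/\mathfrak mS$ is finite over $(C/\mathfrak m)[z]$. By (F3), after elementary operations we may assume $v\equiv e_1$ modulo $\mathfrak m$. Then

$$g\equiv\begin{pmatrix}1&0\\ *&h\end{pmatrix}\pmod{\mathfrak m},$$

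where $h$ has trivial class in $K_1(\hat S/\mathfrak m\hat S)$.

The ring $\hat S/\mathfrak m\hat S$ is finite-dimensional over $(C/\mathfrak m)((z^{-1}))$, and $m-1\ge2$. So $h$ is elementary by (F3). The displayed matrix therefore lifts to some $\gamma\in GL_m(\hat S)$ with $e_1\gamma=e_1$. Replacing $g$ by $g\gamma^{-1}$, we have $vg=e_1$ and $g\equiv1$ modulo $\mathfrak m$.

Write $\mathbf S,\mathbf O,\hat{\mathbf S}$ for the rings of $m\times m$ matrices over $S,O,\hat S$. The $C$-module $\hat{\mathbf S}/(\mathbf S+g\mathbf O)$ is finitely generated, because $g\mathbf O\supseteq t^{-N}\mathbf O$ for large $N$. It vanishes modulo $\mathfrak m$, so it is zero by Nakayama's lemma.

Hence $g-1=\alpha-g\beta$ with $\alpha\in\mathfrak m\mathbf S$ and $\beta\in\mathfrak m\mathbf O$. Put

$$p=1+\alpha=g(1+\beta).$$

The matrix $1+\beta$ has invertible constant term, so $p$ is invertible in $\hat{\mathbf S}$.

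For $s\in\mathbf S$, write $p^{-1}s=s_1+o$ with $s_1\in\mathbf S$ and $o\in\mathbf O$. Then $s-ps_1=po$ is a polynomial in $t$ of degree at most $\deg p$. So $\mathbf S/p\mathbf S$ is a finite $C$-module, and it too vanishes by Nakayama's lemma. Thus $p\in GL_m(S)$.

Finally, $vp=e_1(1+\beta)$ has entries in $S\cap O=B$. Its first entry lies in $1+\mathfrak mB$ and is therefore a unit. So $v$ is completable over the localized ring.

*Global step.* Return to the unlocalized rings. Quillen's patching theorem [L, V.1.6] applies to any, possibly noncommutative, $C$-algebra $S$. It says that a finitely presented $S[u]$-module is extended from $S$ if it is so after localization at each maximal ideal of $C$.

Following Swan and Weibel, define $\theta:S\to S[u]$ by fixing $B$ and sending $t$ to $tu$. By the local step, $\ker\theta(v)$ becomes free after each such localization. It is therefore extended from $S$.

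Setting $u=1$ and $u=0$ shows that $v$ and $v|_{t=0}$ have isomorphic kernels over $S$. The latter row is completable over $B$ by induction on $n$. ∎

We now apply the lemma.

*Suppose $r<n$,* so that $A=S$. By induction on $n-r$, we have $vg=e_1$ for some invertible $g$ over $A[t^{-1}]=S[z^{-1}]$. By (F2), multiplying $g$ on the right by $\operatorname{diag}(1,\dots,1,c)$, for a suitable unit $c$, makes its $K_1$-class trivial. Apply Lemma 4.1 with $f=z$.

*Suppose $r=n$.* We may assume that the first entry $a$ of $v$ is nonzero. Choose a surjection $\mathbb Z^n\to\mathbb Z$ that is injective on the support of $a$. Change the basis of $\mathbb Z^n$ so that it becomes the last coordinate. The new parameters are still $e$-th roots of unity.

Multiply the entries of $v$ on the right by powers of $t$, so that they all lie in $S$ and the constant and leading coefficients of $a$ are units of $B$. The right ideal of $S$ generated by the entries contains a power $t^N$. It also contains $a$, which is a unit modulo $t^N$. So $v$ is unimodular over $S$.

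The module $S/aS$ is finite over $C$, so some monic $f\in C[z]$ lies in $aS$. Then $a$ is a unit of $S[f^{-1}]$, and $vg=e_1$ for some $g\in E_m(S[f^{-1}])$. Lemma 4.1 applies.

This completes the proof of Theorem A. ∎

## 5. Proof of Theorem D

Put $U=U(\mathfrak g)$. We use three standard facts.

1. $U$ is a noetherian domain of finite Krull dimension, and its finitely generated projective modules are stably free [MR].
2. Every prime factor ring of $U$ is a domain [D, 3.7.2].
3. $U$ satisfies the second layer condition. Consequently, for a prime ideal $P$, every finitely generated essential extension of $U/P$ has a finite series of submodules whose factors are nonzero torsion-free modules over prime factor rings of $U$ [J, Ch. 9 and Appendix], [GW, Chs. 12–13].

Let $(a,b_2,\dots,b_m)$ be unimodular, with $m\ge3$. The quotient of $U$ by the ideal $K=U[\mathfrak g,\mathfrak g]$ is a commutative polynomial ring. Over that ring $E_m$ is transitive on unimodular rows, by Suslin's theorem [L, Ch. VI]. Lifting elementary matrices, we may assume $a\in1+K$.

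**Claim.** Let $a_0,b\in U$ and $x,x'\in\mathfrak g$, and put $c=b[x',x]$. For large $N$, every prime ideal containing $a_0+cx^N$ contains both $a_0$ and $c$.

*Proof of the claim.* The derivation $\delta=\operatorname{ad}x'$ of $U$ is locally finite. Its generalized eigenspaces grade $U$ by a finitely generated torsion-free group of weights, which we order. Write $\delta=\delta_s+\delta_n$ for its decomposition into semisimple and locally nilpotent derivations. Every ideal of $U$ is $\delta$-stable, hence graded and $\delta_n$-stable.

Choose $N$ so large that $\delta_n^N(a_0)=0$, and that $\beta+N\alpha\neq\gamma$ whenever $\alpha\ne0$, $\beta$ and $\gamma$ are weights occurring in $x$, $c$ and $a_0$ respectively.

Suppose a prime $P$ contains $a_0+cx^N$ but not $c$. In the domain $U/P$ we have $a_0=-cx^N$ and $\delta(x)\ne0$.

If $\delta_n(x)\ne0$ in $U/P$, then $\delta_n^N(cx^N)\ne0$, since the degree defined by a locally nilpotent derivation is additive in a domain of characteristic zero. This contradicts $\delta_n^N(a_0)=0$.

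Otherwise $\delta_s(x)\neq0$ in $U/P$, so the highest or the lowest weight of $x$ there is nonzero. Comparing the corresponding extreme weights in $a_0=-cx^N$ contradicts the choice of $N$.

Hence $c\in P$, and then $a_0\in P$. This proves the claim.

Apply the claim successively with each $b=b_i$ and each pair $x,x'$ from a basis of $\mathfrak g$. We obtain $a'\in a+\sum b_iU$ such that any prime $P$ containing $a'$ contains $a$ and all the elements $b_i[x',x]$.

Since $a\in1+K$, such a prime omits some $[x',x]$. By fact 2 it then contains every $b_i$, contradicting unimodularity. So $a'$ lies in no prime ideal, and $U/(a'U+P)$ is a torsion $U/P$-module for every prime $P$.

We deduce that $M=U/a'U$ is thin. Otherwise $U/P$ is a subquotient of some $M^s$, for a maximal ideal $P$. Factoring out a maximal complement, we obtain a quotient of $M^s$ that is an essential extension of $U/P$. By fact 3, $M^s$ maps onto a nonzero torsion-free $U/P'$-module for some prime $P'$. This is impossible, since $M^s/M^sP'$ is torsion over $U/P'$.

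By Corollary 2.3 the row is completable. Fact 1 now gives Theorem D. ∎
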